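\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Parabolic equations without subsolutions]
{Convergence of Fully Nonlinear Parabolic Equations without Subsolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large time behavior of two classes of fully nonlinear
parabolic equations on closed manifolds, with no subsolution or stability
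assumption. On a Riemannian manifold, every Hessian flow satisfying the
standard structure conditions converges uniformly, after subtracting a
linear function of time, to a Lipschitz viscosity solution. On a K\"ahler
manifold, the $J$-flow and the inverse $\sigma_k$ flows converge, smoothly
outside an analytic subset, to a canonical current which does not depend
on the initial data. For the $J$-flow this proves a conjecture of Datar,
Mete and Song in all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed connected Riemannian manifold, $n\ge2$, let $\chi$
be a smooth symmetric $(0,2)$ tensor and let $\psi\in C^\infty(M)$. We study
the behavior as $t\to\infty$ of solutions of
\begin{equation}\label{R}
f(\lambda(\nabla^2u+\chi))=e^{u_t+\psi}\quad\text{on }M\times(0,\infty),
\end{equation}
and of its counterpart on K\"ahler manifolds. As in \cite{CNS},
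$\Gamma\subsetneq\R^n$ is an open convex symmetric cone containing the
positive cone, and $f\in C^\infty(\Gamma)\cap C^0(\bar\Gamma)$ is a symmetric
function with
\begin{gather}
f_i>0\ \text{ and }\ f\text{ concave in }\Gamma,\label{f1}\\
f=0\text{ on }\partial\Gamma,\qquad\lim_{R\to\infty}f(R,\dots,R)=\infty.\label{f2}
\end{gather}
A function $\varphi$ is \emph{admissible} if
$\lambda[\varphi]:=\lambda(\nabla^2\varphi+\chi)\in\Gamma$ on $M$.

Guan, Shi and Sui \cite{GSS} derived second order estimates for \eqref{R}
which are uniform in time, with a view to asymptotic behavior. These
estimates assume a subsolution of some kind, and so do the general convergence
theorems for equations of this type. By Guo and Song \cite{GS}, the existence
of a suitable subsolution is equivalent to the existence of a smooth
stationary solution. Our goal is to find out what the flow does when
nothing of the sort is assumed.

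\begin{theorem}\label{thmR}
Assume \eqref{f1} and \eqref{f2}. For every smooth admissible initial
function, \eqref{R} has a smooth admissible solution for all $t\ge0$. The
numbers
\begin{equation}\label{c}
\inf_\varphi\max_M\big(\log f(\lambda[\varphi])-\psi\big),\qquad
\sup_\varphi\min_M\big(\log f(\lambda[\varphi])-\psi\big),
\end{equation}
taken over smooth admissible $\varphi$, have a common value $c$, and
$|u_t-c|\le Ct^{-1/2}$. As $t\to\infty$, $u-ct$ converges uniformly to a
Lipschitz viscosity solution of $f(\lambda[u_\infty])=e^{\psi+c}$.
\end{theorem}

Here $f$ is extended by zero outside $\Gamma$ to define viscosity solutions.

\begin{remark}
The limit need not be $C^2$. On $\R^n/\mathbb Z^n$ take $\chi=g$,
$f=(\sum\lambda_i^{-3})^{-1/3}$ and $e^{-3\psi}=n-1+K\sin^2\pi x_n$. A classical
stationary solution is unique up to a constant, so it depends only on $x_n$.
The equation at $x_n=0$ forces $c<0$. Hence
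$1+u''\le(K\sin^2\pi x_n)^{-1/3}$, which is impossible for large $K$ because the
left side has mean one.
\end{remark}

In K\"ahler geometry subsolutions fail to exist even for the most natural
equations, and our main result concerns this case. Let $M$ be a compact
connected complex manifold of dimension $n$ with K\"ahler forms $\omega$ and
$\chi$. Write $\chi_u=\chi+\ddb u$, call $u$ admissible if $\chi_u>0$, and take
eigenvalues with respect to $\omega$. Let
\begin{equation}\label{Phi}
\Phi(\lambda)=\sum_{k=1}^nb_k\,\sigma_k(\lambda_1^{-1},\dots,\lambda_n^{-1}),
\qquad b_k\ge0,\quad\sum b_k>0,
\end{equation}
with constant $b_k$, and consider
\begin{equation}\label{K}
u_t=-\Theta(\log\Phi(\chi_u)),\qquad
\Theta\in C^\infty(\R),\ \ \Theta'>0,\ \ \Theta''\ge0 .
\end{equation}
For $\Theta(s)=s/n$ this is the complex form of \eqref{R} with $f=\Phi^{-1/n}$.
Up to a constant speed, \eqref{K} also includes the $J$-flow
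$u_t=-\tr_{\chi_u}\omega$ of Donaldson \cite{Do} and Chen \cite{ChX}, and the
flows of \cite{FLM,CS}.

Let $\cP$ be the set of closed positive $(1,1)$-currents in the class $[\chi]$.
For $T\in\cP$ let $T_\ac$ be its absolutely continuous part and
$\langle T^j\rangle$ its non-pluripolar products \cite{BEGZ}. The measure
\[
\Phi\langle T\rangle=\sum_kb_k\binom nk\langle T^{n-k}\rangle\wedge\omega^k
\]
equals $\Phi(T)T^n$ when $T$ is a K\"ahler form. Put
$V(T)=\int_M\langle T^n\rangle$, and define the \emph{slope} of $T$ and the
\emph{minimal slope} by
\[
\mu(T)=\frac1{V(T)}\int_M\Phi\langle T\rangle,\qquad
\zeta=\inf\{\mu(T):T\in\cP,\ V(T)>0\}.
\]

\begin{theorem}\label{thmK}
For arbitrary K\"ahler forms $\omega$ and $\chi$ the following hold.
\begin{enumerate}
\item[(a)] $\zeta=\sup_\varphi\min_M\Phi(\chi_\varphi)$, taken over smooth
admissible $\varphi$.
\item[(b)] There is exactly one $T_\infty\in\cP$ with $(T_\infty)_\ac>0$ a.e.\ and
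\begin{equation}\label{np}
\Phi\langle T_\infty\rangle=\zeta\langle T_\infty^n\rangle .
\end{equation}
\item[(c)] There is a proper analytic subset $Z\subset M$ outside of which
$T_\infty$ is a smooth K\"ahler form. For every smooth admissible initial
function, the solution of \eqref{K} exists for all time, and
$\chi_{u(t)}\to T_\infty$ as currents on $M$ and in
$C^\infty_{\rm loc}(M\setminus Z)$.
\end{enumerate}
\end{theorem}

For the $J$-equation, Datar, Mete and Song \cite{DMS} introduced the invariant
\begin{equation}\label{zmin}
\zeta_{\min}=\inf\frac{n\,(\pi^*[\chi]-[D])^{n-1}\cdot\pi^*[\omega]}{(\pi^*[\chi]-[D])^n}.
\end{equation}
The infimum is over modifications $\pi:Y\to M$ by K\"ahler manifolds and
effective real divisors $D$ such that $\pi^*[\chi]-[D]$ is big and nef. They
conjectured that the $J$-equation with this constant is solved by a unique
K\"ahler current, which arises as the limit of the $J$-flow.

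\begin{lemma}\label{lemB}
If $\Phi=\sum\lambda_i^{-1}$, then $\zeta=\zeta_{\min}$.
\end{lemma}

In this case $T_\infty\ge\omega/\zeta$, so Theorem \ref{thmK} proves the conjecture.

\begin{corollary}\label{corJ}
On any compact K\"ahler manifold there is a unique K\"ahler current
$T\in[\chi]$ with $n\langle T^{n-1}\rangle\wedge\omega=\zeta_{\min}\langle T^n\rangle$.
The $J$-flow converges to $T$ from every initial metric, smoothly outside a
proper analytic subset.
\end{corollary}

\begin{remark}
Part (a) and Lemma \ref{lemB} identify $\zeta_{\min}$ with the $J$-slope of
\cite{GS}, where a relation between the two was predicted. We do not
identify the smallest possible $Z$. In the complex case we treat only the
operators \eqref{Phi}, and we prove the formula \eqref{zmin} only for the
$J$-equation.
\end{remark}

Song and Weinkove \cite{SW} showed that the $J$-flow converges smoothly if
and only if a subsolution exists. Convergence under a subsolution was
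extended to other equations in \cite{FLM,CS,PT}, and G.~Chen \cite{ChG} found a
numerical criterion for the $J$-equation. Without a subsolution, the
convergence results known to us concern metrics with symmetry \cite{FL,DMS} or
borderline classes, as in \cite{FLSW,Mu}. Existence and uniqueness of $T$ on
surfaces is proved in \cite{DMS}. For large time results in the spirit of
Theorem \ref{thmR} on degenerate viscous Hamilton--Jacobi equations, see
\cite{CGMT}.

Both theorems start from a bound $u_{tt}\le C/t$, of a kind familiar from the
K\"ahler--Ricci flow \cite{GLZ2}. It shows that the limits of \eqref{K} are weak
subsolutions with the best possible constant. We then build weak
subsolutions by convex duality, testing the dual problem with solutions of
Monge--Amp\`ere equations. This device comes from the work of Lamari \cite{La},
Chiose \cite{Chi} and Popovici \cite{Po} on big classes. The main new point is
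Proposition \ref{barrier}: a \emph{singular} strict subsolution, in a sense
close to that of \cite{Sz}, always exists at the critical constant. It
replaces the smooth subsolution in the second order estimate.

Section \ref{s2} establishes long time existence. Section \ref{s3} studies
$u_t$ and proves Theorem \ref{thmR}. Parts (a) and (b) of Theorem \ref{thmK}
are proved in Section \ref{s4}, part (c) in Section \ref{s5}, and Lemma
\ref{lemB} in the Appendix.

We write both equations as $u_t=G(U)-\psi$, where $U=\nabla^2u+\chi$ in
\eqref{R}, and $U=\chi_u$, $\psi=0$ in \eqref{K}. We put
\[
\cL=G^{ij}\nabla_{ij}-\partial_t,\qquad G_i=\partial G/\partial\lambda_i,\qquad
\cG=\sum G_i,
\]
with complex derivatives in the K\"ahler case. The mean of $u(\cdot,t)$ is
$\bar u(t)$. Constants $C$ do not depend on time unless we say so.

\section{Existence and $C^1$ estimates}\label{s2}

Since $\cL u_t=0$, the function $\max_Mu_t$ is nonincreasing and $\min_Mu_t$ is
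nondecreasing. Thus $f$, respectively $\Phi$, stays in a compact subinterval
of $(0,\infty)$. Admissible functions satisfy $\Delta u\ge-C$, so Green's formula gives
\begin{equation}\label{green}
\max_Mu-\bar u\le C .
\end{equation}

\subsection*{The Riemannian case}
Let $F(A)=f(\lambda(A))$. Concavity and positivity of $f$ give
$\sum f_i(\lambda)\xi_i\ge0$ for all $\lambda,\xi\in\Gamma$. Together with
\eqref{f2} this yields
\begin{equation}\label{sumf}
\sum f_i\ge\kappa_0(\Lambda)>0\quad\text{on }\{f\le\Lambda\}.
\end{equation}
The next lemma is a form of Yuan's partial uniform ellipticity \cite{Yu}.

\begin{lemma}\label{pue}
There is $\theta>0$ such that $F^{ij}(A)e_ie_j\ge\theta\sum F^{ii}(A)$ whenever
$\lambda(A)\in\Gamma$, $|e|=1$ and $A(e,e)<0$.
\end{lemma}

\begin{proof}
Diagonalize $A$ with $\lambda_1\le\dots\le\lambda_n$, so that $f_1\ge\dots\ge f_n$
and $\lambda_1<0$. Let $p$ be the number of $\lambda_i\le|\lambda_1|/n$. These have
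negative sum, so $p<n$. Averaging them shows that $\Gamma$ contains a vector
with $p$ negative entries. Hence it contains
$\xi=(-1,\dots,-1,K,\dots,K)$, with $p$ entries $-1$ and $K=K(\Gamma)$. From
$\sum f_i\xi_i\ge0$ we get $f_p\ge f_1/(nK)$. Finally, $A(e,e)<0$ forces
$\sum_{i\le p}e_i^2\ge1/(n+1)$.
\end{proof}

\begin{proposition}\label{grad}
If $u\in C^2(M)$ is admissible and $f(\lambda[u])\le\Lambda$, then
$|\nabla u|\le C$, where $C$ depends only on $\Lambda$, $f$, $\chi$ and $(M,g)$.
\end{proposition}

\begin{proof}
We double variables as in \cite{IL}. Let $K=1+\operatorname{osc}u$ and
$\phi(d)=2Nd-N^2d^2$, with $N$ large. Suppose that $u(x)-u(y)-K\phi(d(x,y))$
has a positive maximum on $\{d\le1/N\}$. At the maximum point $0<d<1/N$.
Identify $T_yM$ with $T_xM$ by parallel transport along the minimal geodesic.
Let $e$ be its direction and $\mathcal R$ the reflection in $e^\perp$.

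Move $x$ and $y$ along geodesics with velocities $\xi$ and $\mathcal R\xi$. Then
$|d'|=2|\langle\xi,e\rangle|$ and, by the second variation formula,
$d''\le Cd|\xi|^2$. Also $\phi''=-2N^2$ and $0\le d\phi'\le1$. Hence $A=U(x)$ and
$B=\mathcal RU(y)\mathcal R$ satisfy
\[
B\ge A+8N^2K\,e\otimes e-CKI,
\]
with $C$ independent of $N$. Moving only $x$, in the direction $e$, gives
$A(e,e)\le-2N^2K+C<-N^2K$.

Let $A_s=A+s(e\otimes e-\frac\theta2I)$ for $0\le s\le N^2K$. Then $A_s(e,e)<0$. By
Lemma \ref{pue}, $\frac d{ds}F(A_s)\ge\frac\theta2\sum F^{ii}>0$, so $\lambda(A_s)$ stays
in $\Gamma$. By \eqref{sumf}, $F(A_{N^2K})>\Lambda$ if $N$ is large. But for large
$N$ we also have $B\ge A_{N^2K}$, which contradicts $F(B)\le\Lambda$.

Therefore $|\nabla u|\le2NK$. On the ball of radius $1/(4N)$ around a minimum
point of $u$ we then have $\max u-u\ge K/2-1$, and \eqref{green} bounds $K$.
\end{proof}

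By \cite[Corollary 1.8]{GSS}, a solution of \eqref{R} on a closed manifold
continues as long as its gradient stays bounded. So it exists for all time.

\subsection*{The K\"ahler case}
Each $\sigma_k(\lambda^{-1})^{-1/k}=(\sigma_n/\sigma_{n-k})^{1/k}$ is concave, hence so is
$\sigma_k(\lambda^{-1})^{-1/n}$. Since $(\sum b_ky_k^{-n})^{-1/n}$ is concave and
nondecreasing in $y$, it follows that $\Phi^{-1/n}$ is concave. In particular
$\Phi$ is convex and $G$ is concave. Moreover $\log\Phi$ is convex in the
variables $\log\lambda_i$, so $G$ is concave in these variables. By symmetry this gives
\begin{equation}\label{strong}
\Big(G_{ij}+\frac{G_i}{\lambda_i}\delta_{ij}\Big)\le0,\qquad
\frac{\lambda_iG_i-\lambda_jG_j}{\lambda_j-\lambda_i}\ge0,\qquad
\frac{G_i-G_j}{\lambda_j-\lambda_i}\ge\frac{G_i}{\lambda_j},
\end{equation}
where the third inequality is a rearrangement of the second.

Let $S=\tr_\omega\chi_u$. Along the flow $C^{-1}\le\Phi\le C$, so $S\ge C^{-1}$ and
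$\min\lambda_i\le C$. From \eqref{Phi} and \eqref{strong} we read off
\begin{equation}\label{Gb}
\begin{gathered}
C^{-1}\le\sum\lambda_iG_i\le C,\qquad\cG\ge C^{-1},\\
\lambda_i\ge C^{-1}S^{1-n},\qquad C^{-1}S^{-n-1}\le G_i\le CS^{n-1}.
\end{gathered}
\end{equation}
Apply $\Delta$ to \eqref{K} at a point where $U$ is diagonal, commute derivatives
and use \eqref{strong}. As in \cite{FLM},
\[
\cL S\ge\sum_{i,j,k}\frac{G_i}{\lambda_j}|\nabla_kU_{i\bar j}|^2-C_1S\cG
\ge\frac1S\sum_iG_i|\nabla_iS|^2-C_1S\cG .
\]
In the last step we kept the terms $k=j$ and used
$\nabla_jU_{i\bar j}=\nabla_iU_{j\bar j}$ and the Cauchy--Schwarz inequality. Thus
\begin{equation}\label{logS}
\cL\log S\ge-C_1\cG,
\end{equation}
where $C_1$ depends only on the curvature of $\omega$.

By \eqref{Gb}, $\cL(-u)\ge C^{-1}\cG-C$. The maximum principle for
$\log S-Au-Bt$, with $A$ and $B$ large, bounds $S$ on finite time intervals.
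Wherever $S$ is bounded the equation is uniformly parabolic. There $u_t$ is
H\"older continuous by the Krylov--Safonov theorem. The complex Evans--Krylov
estimate \cite{TWWY} and Schauder theory then give interior bounds for all
derivatives of $\chi_u$. So the solution of \eqref{K} exists for all time.

\section{Asymptotic behavior of $u_t$}\label{s3}

In this section $u$ solves either equation. Since $f$ and $\Phi^{-1/n}$ are
concave, there is $\kappa>0$ such that $D^2G(B,B)\le-\kappa(DG(B))^2$ along the
solution. Differentiating twice in $t$ gives $\cL u_{tt}\ge\kappa u_{tt}^2$. The
maximum principle for $tu_{tt}$ yields
\begin{equation}\label{utt}
u_{tt}\le\frac1{\kappa t}.
\end{equation}
Let $p(s)$ and $q(s)$ be the maximum and minimum of $u(\cdot,s)-u(\cdot,0)$. By the
comparison principle, $q(s)\le u(\cdot,t+s)-u(\cdot,t)\le p(s)$ for all $t\ge0$.
Combining this with \eqref{utt} on $[t,t+s]$ and on $[t-s,t]$, we obtain
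\begin{equation}\label{ut}
\frac{q(s)}s-\frac s{\kappa t}\le u_t(x,t)\le\frac{p(s)}s+\frac s{\kappa(t-s)},
\qquad0<s<t .
\end{equation}

\begin{proposition}\label{speed}
Let $c=\lim_{t\to\infty}\max_Mu_t$. Then
\begin{equation}\label{pq}
q(s)\le cs\le p(s),\qquad c=\inf_\varphi\max_M(G[\varphi]-\psi),
\end{equation}
and $u_t\to c$ in $L^1(M)$.
\end{proposition}

\begin{proof}
The first claim follows by letting $t\to\infty$ in \eqref{ut}. Taking
$\varphi=u(\cdot,t)$ shows that the infimum is at most $c$. Conversely, if
$G[\varphi]-\psi\le b$, then $u\le\varphi+bt+C$ by comparison. Hence
$cs\le p(s)\le bs+C$ for all $s$, and $c\le b$.

By \eqref{green} and \eqref{pq}, $ct-C\le\bar u(t)\le ct+o(t)$. For $\epsilon>0$,
\eqref{utt} gives $\bar u'\le\bar u'(t)+\epsilon/\kappa$ on $[t,(1+\epsilon)t]$. Therefore
\[
c\epsilon t-o(t)\le\bar u((1+\epsilon)t)-\bar u(t)\le\epsilon t\,(\bar u'(t)+\epsilon/\kappa),
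\]
and $\liminf\bar u'\ge c$. Since $u_t\le c+o(1)$, we get $u_t\to c$ in $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmR}]
Proposition \ref{grad} gives $p(s)-q(s)\le C$. By \eqref{pq}, both $p(s)-cs$ and
$q(s)-cs$ are bounded. Taking $s=\sqrt t$ in \eqref{ut} gives
$|u_t-c|\le Ct^{-1/2}$. In particular the second number in \eqref{c} is at
least $c$. It is at most the first, as one sees at a maximum point of the
difference of two admissible functions.

The function $v=u-ct$ is bounded and uniformly Lipschitz. Choose
$t_j\to\infty$ with $v(t_j)\to u_\infty$ uniformly. For fixed $s\ge0$ we also have
$v(t_k+s)\to u_\infty$, because $v_t\to0$. By comparison,
\[
\|v(t_j+s)-v(t_k+s)\|_\infty\le\|v(t_j)-v(t_k)\|_\infty .
\]
Letting $k\to\infty$ gives $\|v(t_j+s)-u_\infty\|_\infty\le\|v(t_j)-u_\infty\|_\infty$ for
all $s\ge0$. So $v(t)\to u_\infty$ uniformly. Since $f(\lambda[v])\to e^{\psi+c}$
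uniformly, $u_\infty$ is a viscosity solution.
\end{proof}

\section{Weak subsolutions and the minimal slope}\label{s4}

From now on $M$ is K\"ahler. We use $\omega$ to identify $(1,1)$-forms with
Hermitian endomorphisms and write $a\cdot A=\tr(aA)$. Functions are integrated
against $\omega^n$, and $|E|=\int_E\omega^n$. The set $\cP$ is convex and weakly
compact. We need two facts from pluripotential theory.

\smallskip
(P1) \emph{For $T\in\cP$, the absolutely continuous part of
$\langle T^{n-k}\rangle\wedge\omega^k$ is $T_\ac^{n-k}\wedge\omega^k$.}

By \cite{GLZ1}, for bounded plurisubharmonic $\phi$ and $0\le h\in L^1$, the
Monge--Amp\`ere measure of $\phi$ dominates $h$ if and only if
$\frac1na^{i\bar j}\phi_{i\bar j}\ge h^{1/n}$ as distributions for all constant $a>0$
with $\det a=1$. The latter means $\det(\phi_{i\bar j})_\ac\ge h$ a.e. This is (P1)
for $k=0$ and bounded potentials. Unbounded potentials are treated by
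truncation and plurifine locality \cite{BEGZ}. For $k>0$, expand
$\langle(T+s\omega)^n\rangle$ in $s$.

\smallskip
(P2) \emph{Let $R\in\cP$ with $V(R)>0$, and let $0\le\rho\in L^\infty$ with
$\int\rho=V(R)$. There is $T\in\cP$ with $\langle T^n\rangle=\rho\,\omega^n$ and
$\int\langle T^{n-k}\rangle\wedge\omega^k=\int\langle R^{n-k}\rangle\wedge\omega^k$ for all $k$.}

This is due to Darvas, Di Nezza and Lu. The envelope of the singularity type
of $R$ is a model potential with the same mixed masses as $R$, and these
masses depend only on the singularity type \cite{DDL1}. The Monge--Amp\`ere
equation is solvable with a prescribed model singularity type
\cite[Theorem A]{DDL2}.

\smallskip
Let $\cK$ be a nonempty, closed, convex, unitarily invariant set of nonnegative
Hermitian matrices, stable under adding nonnegative matrices. For $a\ge0$ put
$H_\cK(a)=\inf_{A\in\cK}a\cdot A$. This function is concave, and
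$0\le H_\cK(a)\le C\tr a$.

\begin{lemma}\label{dual}
{\rm(i)} A positive $(1,1)$-current $T$ has $T_\ac\in\cK$ a.e.\ if and only if
$\int a\cdot T\ge\int H_\cK(a)$ for all continuous $a\ge0$ with compact support.
In particular this condition is weakly closed.

{\rm(ii)} Suppose that for every continuous $a>0$ on $M$ there is $T\in\cP$ with
$\int a\cdot T\ge\int H_\cK(a)$. Then some $T\in\cP$ has $T_\ac\in\cK$ a.e.
\end{lemma}

\begin{proof}
(i) Necessity follows from $T\ge T_\ac$. For sufficiency, use cutoffs times a
countable dense set of constant $a>0$ in a unitary frame, and apply Lebesgue
differentiation.

(ii) The function $\int a\cdot T-\int H_\cK(a)$ is affine and continuous in $T\in\cP$
and convex in $a$. By the minimax theorem \cite{Fan}, a single $T$ makes it
nonnegative for all $a>0$. Now apply (i).
\end{proof}

For $r>0$ let $\Sigma_r=\{A>0:\Phi(A)\le r\}$ and $H_r=H_{\Sigma_r}$. A closed positive
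current $T$ is an \emph{$r$-subsolution} if $T_\ac\in\Sigma_r$ a.e.

\begin{lemma}\label{ops}
{\rm(i)} Let $w_1,w_2$ be $\chi$-plurisubharmonic,
$w=\frac1k\log(e^{kw_1}+e^{kw_2})$ and $\theta=e^{k(w_1-w)}$. Then a.e.
\[
(\chi_w)_\ac\ge\theta(\chi_{w_1})_\ac+(1-\theta)(\chi_{w_2})_\ac
+k\theta(1-\theta)\,i\partial(w_1-w_2)\wedge\bar\partial(w_1-w_2).
\]
In particular, $r$-subsolutions are stable under taking maxima of potentials.

{\rm(ii)} Let $\chi_v\ge0$ and $a\cdot(\chi_v)_\ac\ge b$ a.e., where $a>0$ and $b$ are
continuous. Then the convolutions $v_s$ in a coordinate chart satisfy
$\chi_{v_s}\ge-o(1)$ and $a\cdot\chi_{v_s}\ge b-o(1)$ locally uniformly as $s\to0$. If
$\varphi$ is smooth and $v-\varphi$ has a maximum at $x_0$, then
$a\cdot\chi_\varphi\ge b$ at $x_0$.
\end{lemma}

\begin{proof}
(i) For convolutions of local potentials there is equality. All terms on the
right are nonnegative and converge a.e., so Fatou's lemma gives the
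inequality. For maxima let $k\to\infty$ and use Lemma \ref{dual}(i).

(ii) Use $\chi_v\ge0$ and $a(x)\ge(1-o(1))a(y)$ as $|x-y|\to0$. If the last claim
failed, $v-\varphi$ would be strictly subharmonic near $x_0$ for the constant
coefficient operator $a(x_0)$.
\end{proof}

\begin{lemma}\label{meas}
If $T\in\cP$ is an $r$-subsolution, then $V(T)>0$ and
$\Phi\langle T\rangle\le r\langle T^n\rangle$ as measures.
\end{lemma}

\begin{proof}
Positivity of $V(T)$ follows from (P1). On a small ball write $T=\ddb\phi$ and
choose a constant metric with $\omega_0\le\omega\le(1+\epsilon)\omega_0$. Then $T$ is an
$r$-subsolution with respect to $\omega_0$. For large $K$, so is $\ddb\phi_j$, where
$\phi_j=\max(\phi,K|z|^2-j)$. By convexity, so are its convolutions.

For the convolutions the desired inequality, with $\omega_0$ in place of $\omega$,
holds pointwise. It passes to $\phi_j$ by the Bedford--Taylor convergence theorem.
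Restrict it to the plurifine open set $\{\phi>K|z|^2-j\}$ and let $j\to\infty$. This gives
$\Phi\langle T\rangle\le(1+\epsilon)^nr\langle T^n\rangle$ on the ball, and $\epsilon$ is arbitrary.
\end{proof}

The following lemma is the key to both the uniqueness and the regularity of
$T_\infty$.

\begin{lemma}\label{key}
Let $R\in\cP$ with $V(R)>0$, and let $r=\mu(R)$. There is $\gamma>0$ such that the
following hold for every continuous $a>0$.

{\rm(i)} Some $T\in\cP$ satisfies $\int a\cdot T\ge\int H_r(a)$.

{\rm(ii)} For every Borel set $E$ with $|E|\ge|M|/2$, some $T\in\cP$ satisfies
\[
\int a\cdot T\ge(1+\gamma)\int_{M\setminus E}H_r(a).
\]
\end{lemma}

\begin{proof}
The function $r\mapsto H_r(a)$ is positive and convex. Let $-\tau$ be its right
derivative at $r$. Then
\begin{equation}\label{lag}
a\cdot A\ge H_{\Phi(A)}(a)\ge H_r(a)-\tau\,(\Phi(A)-r)\quad\text{for all }A>0.
\end{equation}
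For $s\ge1$ we have $\Phi(sA)\le\Phi(A)/s$ and $\Phi(A/s)\le s^n\Phi(A)$. Hence
\begin{equation}\label{scale}
H_{r/s}\le sH_r,\qquad H_{s^nr}\le H_r/s,\qquad
\frac{H_r(a)}{nr}\le\tau\le\frac{H_r(a)}r .
\end{equation}
So $\tau$ is a positive bounded Borel function on $M$.

Write $V=V(R)$. Given a bounded $\rho>0$ with $\int\rho=V$, let $T$ be as in (P2).
By (P1), $\det T_\ac=\rho$ a.e., and
\begin{equation}\label{mass}
\int(\Phi(T_\ac)-r)\rho\le\int\Phi\langle T\rangle-rV=0 .
\end{equation}
For (i), take $\rho=V\tau/\int\tau$ and integrate \eqref{lag} with $A=T_\ac$.

For (ii), let $N=M\setminus E$; we may assume $|N|>0$. By Maclaurin's inequality we
can fix $s\in(0,1)$ such that $\det A\le2sV/|M|$ implies $\Phi(A)\ge r+1$. Take
\[
\rho=\frac{sV}{|E|}\ \text{ on }E,\qquad
\rho=\frac{(1-s)V\tau}{\int_N\tau}\ \text{ on }N .
\]
Then $\Phi(T_\ac)\ge r+1$ on $E$, so \eqref{mass} gives
$\int_N(\Phi(T_\ac)-r)\rho\le-sV$. Integrating \eqref{lag} over $N$ and using
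\eqref{scale}, we find
\[
\int a\cdot T\ge\int_NH_r(a)+\frac s{1-s}\int_N\tau
\ge\Big(1+\frac s{nr}\Big)\int_NH_r(a).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmK}{\rm(a), (b)}]
Let $\zeta^*=\sup_\varphi\min_M\Phi(\chi_\varphi)$. By Proposition \ref{speed},
$c=-\Theta(\log\zeta^*)$ and $\Phi(\chi_u)\to\zeta^*$ in $L^1$. By \eqref{scale},
\[
a\cdot\chi_u\ge\min\{1,\zeta^*/\Phi(\chi_u)\}\,H_{\zeta^*}(a)\quad\text{for }a\ge0 .
\]
By Lemma \ref{dual}(i), every weak limit of $\chi_{u(t)}$ as $t\to\infty$ is a
$\zeta^*$-subsolution. Lemma \ref{meas} then gives $\zeta\le\zeta^*$.

Conversely, let $R\in\cP$ with $V(R)>0$, and let $r=\mu(R)$. By Lemmas \ref{key}(i)
and \ref{dual}(ii) there is an $r$-subsolution $\chi_v\in\cP$. For smooth admissible
$\varphi$ put $a=-D\Phi(\chi_\varphi)>0$. Convexity gives
\[
a\cdot(\chi_v)_\ac\ge a\cdot\chi_\varphi+\Phi(\chi_\varphi)-r .
\]
By Lemma \ref{ops}(ii), $\Phi(\chi_\varphi)\le r$ at a maximum point of $v-\varphi$. Thus
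$\zeta^*\le\mu(R)$, and (a) follows.

Let $T\in\cP$ be any $\zeta$-subsolution. Since $\mu(T)\ge\zeta$, the inequality of
Lemma \ref{meas} is an equality. So $T$ solves \eqref{np} and, by (P1),
\begin{equation}\label{ae}
\Phi(T_\ac)=\zeta\quad\text{a.e.}
\end{equation}
Suppose $\chi_{w_1}$ and $\chi_{w_2}$ are $\zeta$-subsolutions, and let
$w=\log(e^{w_1}+e^{w_2})$. By Lemma \ref{ops}(i), $\Phi((\chi_w)_\ac)\le\zeta$, with
strict inequality where $\nabla(w_1-w_2)\ne0$. By \eqref{ae} that set is null.
Since $w_1,w_2\in W^{1,1}(M)$, the difference $w_1-w_2$ is constant.

Hence $\cP$ contains exactly one $\zeta$-subsolution $T_\infty$, and it solves
\eqref{np}. Any solution of \eqref{np} with $T_\ac>0$ a.e.\ is a
$\zeta$-subsolution by (P1). This proves (b). It also proves that
$\chi_{u(t)}\to T_\infty$ as currents.
\end{proof}

\section{Estimates for second derivatives}\label{s5}

We first construct the barrier. For a unit vector $e$, let $ee^*$ be the
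orthogonal projection onto $\mathbb Ce$.

\begin{proposition}\label{barrier}
There are $\delta>0$ and a $\chi$-plurisubharmonic function $v\le0$ such that,
almost everywhere,
\begin{equation}\label{bar}
(\chi_v)_\ac-\delta I+ee^*\in\Sigma_\zeta\quad\text{for all unit vectors }e .
\end{equation}
\end{proposition}

\begin{proof}
The set $\cK=\{A\ge0:A+ee^*\in\Sigma_\zeta\text{ for all }|e|=1\}$ is of the type
considered in Lemma \ref{dual}, and it contains $\Sigma_\zeta$. Thus
$H_\cK(a)\le H_\zeta(a)\le C_0\tr a$. We apply Lemma \ref{dual}(ii) to $\cK+\delta I$.
It suffices to find $\delta>0$ such that, for each continuous $a>0$ with
$\int\tr a=1$, some $T\in\cP$ satisfies
\[
\int a\cdot T\ge h+\delta,\qquad\text{where }h=\int H_\cK(a).
\]

Almost everywhere, $\Phi((T_\infty)_\ac+ee^*)<\zeta$ for all unit $e$. So we can fix
$\eta>0$ such that $E=\{(T_\infty)_\ac-\eta I\in\cK\}$ has $|E|\ge|M|/2$. Let $\gamma$ be
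given by Lemma \ref{key} for $R=T_\infty$, whose slope is $\zeta$. Choose $\beta>0$ with
$\chi\ge2\beta\omega$, and define $\epsilon$ by $(1+\gamma)C_0\epsilon=\gamma\beta/2$. There are three
cases.

If $h\le\beta$, then $\int a\cdot\chi\ge h+\beta$.

If $\int_E\tr a\ge\epsilon$, then $\int a\cdot T_\infty\ge h+\eta\epsilon$.

Otherwise, Lemma \ref{key}(ii) provides $T\in\cP$ with
\[
\int a\cdot T\ge(1+\gamma)(h-C_0\epsilon)\ge h+\gamma\beta/2 .
\]
So $\delta=\min\{\beta,\eta\epsilon,\gamma\beta/2\}$ works.
\end{proof}

Let $e$ be a unit eigenvector for the largest eigenvalue $\lambda_1$ of $\chi_u$. By
\eqref{bar} and concavity,
\[
c\le G(\chi_u)+DG\cdot\big((\chi_v)_\ac-\delta I+ee^*-\chi_u\big),
\]
where $DG$ is evaluated at $\chi_u$. Also $DG\cdot ee^*=G_1\le C/S$ by \eqref{Gb}.
Hence at each time
\begin{equation}\label{lin}
DG\cdot((\chi_v)_\ac-\chi_u)\ge c-u_t+\delta\cG-C/S\quad\text{a.e.}
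\end{equation}
The right side is continuous, so Lemma \ref{ops}(ii) applies. Since
$\cG\ge C^{-1}$, we can fix $t_0$ and $S_0$ such that
\begin{equation}\label{small}
\max_Mu_t-c+C/S\le\tfrac12\delta\cG\qquad\text{wherever }t\ge t_0\text{ and }S\ge S_0 .
\end{equation}

\begin{lemma}\label{C0}
For $t\ge t_0$ we have $u-\max_Mu\ge v-C$.
\end{lemma}

\begin{proof}
We follow the argument of B\l ocki and Sz\'ekelyhidi \cite{Bl,Sz}. Fix $t$ and
normalize $\max u=0$. Let $v-u$ attain its maximum $m$ at $x_0$. Take
coordinates $z$ centered at $x_0$, of uniform size, defined on $\{|z|<2\}$. Fix
$\epsilon>0$ with $\epsilon\,\ddb|z|^2\le\frac\delta4\omega$, and put $h=v_s-u-\epsilon|z|^2$. For small $s$,
\[
h(0)\ge m-\epsilon/4,\qquad h\le m-3\epsilon/4\ \text{ on }\{|z|=1\}.
\]
Let $P$ be the set of points of the unit ball at which $h$ has a supporting
plane from above of slope at most $\epsilon/4$. The Alexandrov maximum principle
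gives $\int_P\det(-D^2h)\ge C^{-1}$.

On $P$ we have $D^2h\le0$, so $DG\cdot(\chi_{v_s}-\chi_u)\le\frac\delta4\cG$. By \eqref{lin},
\eqref{small} and Lemma \ref{ops}(ii), $S\le S_0$ on $P$ when $s$ is small. Since
$\chi_{v_s}\ge-o(1)$, it follows that $-\Delta h\le C$ on $P$. Hence
$\det(-D^2h)\le C$ there, and $|P|\ge C^{-1}$.

On $P$ we also have $h\ge m-\epsilon$, so $u\le\epsilon-m$. Now \eqref{green} gives $m\le C$.
\end{proof}

\begin{proposition}\label{C2}
Let $A=1+2C_1/\delta$, with $C_1$ as in \eqref{logS}. Then $S\le Ce^{-Av}$ on
$M\times[t_0,\infty)$.
\end{proposition}

\begin{proof}
The function $Q=\log S+A(v-u+\bar u)$ is upper semicontinuous. Suppose its
maximum over $M\times[t_0,t_1]$ is attained at a time greater than $t_0$. At that
point $(\log S)_t\ge A(u_t-\bar u')$. Lemma \ref{ops}(ii), applied to \eqref{lin} with
$\varphi=u-A^{-1}\log S$, gives
\[
-DG\cdot\ddb\log S\ge A\,(c-u_t+\delta\cG-C/S).
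\]
Adding the two inequalities and using \eqref{logS}, we obtain
\[
C_1\cG\ge-\cL\log S\ge A\,(c-\bar u'+\delta\cG-C/S).
\]
Since $\bar u'\le\max u_t$, \eqref{small} and the choice of $A$ force $S\le S_0$ at this
point. By Lemma \ref{C0}, $Q\le C$ there. The maximum of $Q$ at time $t_0$ is
finite, so $Q\le C$ for all $t\ge t_0$. Finally $u-\bar u\le C$ by \eqref{green}.
\end{proof}

The function $v$ need not be bounded on any open set, so one more step is needed.

\begin{proof}[Proof of Theorem \ref{thmK}{\rm(c)}]
Let $B$ be a coordinate ball and $Q=B\times(t-1,t]$, with $t\ge t_0+1$. Let $\eta$ be a
smooth cutoff vanishing near the parabolic boundary of $Q$. By \eqref{logS},
$\cL S\ge S^{-1}\sum G_i|\nabla_iS|^2-C_1S\cG$. The first term absorbs the cross
term in $\cL(\eta^2S)$, and we get
\[
\cL(\eta^2S)\ge-CS(1+\cG).
\]
The parabolic Alexandrov estimate \cite{Ts} and the polynomial bounds
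\eqref{Gb} now give
\begin{equation}\label{abp}
\sup_Q(\eta^2S)^{2n+1}\le C\int_Q\frac{(S(1+\cG))^{2n+1}}{(\min_iG_i)^{2n}}
\le C\int_QS^p\le C\int_Be^{-pAv},
\end{equation}
where $p$ depends only on $n$.

Let $Z$ be the set where the Lelong number of $v$ is at least $1/(pA)$. It is a
proper analytic subset by Siu's theorem \cite{Si}, and it does not depend on
$u$. By Skoda's theorem \cite{Sk}, $e^{-pAv}\in L^1_{\rm loc}(M\setminus Z)$. Thus
\eqref{abp} bounds $S$ on compact subsets of $M\setminus Z$, uniformly in $t$.
Together with \eqref{green}, this also bounds $u-\bar u$ on such sets.

The interior estimates at the end of Section \ref{s2} now bound all
derivatives of $\chi_u$ on compact subsets of $M\setminus Z$, and \eqref{Gb} bounds
$\chi_u$ from below there. Since $\chi_{u(t)}\to T_\infty$ as currents, the convergence
holds in $C^\infty_{\rm loc}(M\setminus Z)$, and $T_\infty$ is a K\"ahler form on $M\setminus Z$.
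\end{proof}

\section{Appendix: Proof of Lemma \ref{lemB}}

Let $(\pi,D)$ be as in \eqref{zmin}. Add $[D]$ to a current with minimal
singularities in $\pi^*[\chi]-[D]$ and push the sum forward to $M$. For big and nef
classes the non-pluripolar masses of such currents are the intersection
numbers \cite{BEGZ}. So we obtain an element of $\cP$ whose slope is the
quotient in \eqref{zmin}. Hence $\zeta\le\zeta_{\min}$.

For the converse we show that Demailly's approximation \cite{De} nearly
preserves subsolutions of the $J$-equation.

\emph{Step 1: Bergman kernels.} Let $B\subset\mathbb C^n$ be a ball and $\omega_0$ the
Euclidean metric. Let $\phi$ be plurisubharmonic near $\bar B$, with $\ddb\phi$ a
$\zeta$-subsolution with respect to $\omega_0$. Let $K$ be the Bergman kernel of
$L^2(B,e^{-m\phi})$ on the diagonal. We claim that $\frac1m\ddb\log K$ is also a
$\zeta$-subsolution.

Convolutions of $\phi$ are subsolutions, and their kernels decrease to $K$. By
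Lemma \ref{dual}(i) we may therefore assume that $\phi$ is smooth. Fix $x\in B$ and
let $h_0$ be the reproducing kernel at $x$, normalized to have norm one. Then
$|h_0(x)|^2=K(x)$. The Bergman metric $\beta=\ddb\log K$ satisfies
\[
|\xi|^2_\beta\ge\frac{|dh_x(\xi)|^2}{K(x)\|h\|^2}
\quad\text{for all holomorphic $h\ne0$ with }h(x)=0 .
\]
Taking $h=(z_j-x_j)h_0$ gives $|dz_j|^2_\beta\le\|(z_j-x_j)h_0\|^2$ at $x$. By the
reproducing property, $(\bar z_j-\bar x_j)h_0$ is orthogonal to all holomorphic
functions. H\"ormander's estimate for the minimal solution of $\bar\partial$ therefore gives
\[
\|(z_j-x_j)h_0\|^2=\|(\bar z_j-\bar x_j)h_0\|^2
\le\frac1m\int_B|dz_j|^2_{\ddb\phi}\,|h_0|^2e^{-m\phi}.
\]
Summing over $j$, we get $\tr_\beta\omega_0\le\zeta/m$, as claimed.

\emph{Step 2: Gluing.} Write $T_\infty=\chi_w$ and fix $\epsilon\in(0,1)$. Choose finitely
many coordinate balls $B_j''\Subset B_j'\Subset B_j$ such that the $B_j''$ cover $M$. We
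require that near $\bar B_j$ we have $\chi=\ddb\rho_j$, and that the Euclidean metric
$\omega_j$ satisfies $\omega_j\le\omega\le(1+\epsilon)\omega_j$. Let $K_j$ be the Bergman kernel of
$B_j$ with weight $e^{-m(\rho_j+w)}$, and put $w_j=\frac1m\log K_j-\rho_j$. By Step 1,
$\chi_{w_j}$ is a $(1+\epsilon)\zeta$-subsolution on $B_j$.

As in \cite{De}, we have $w_j\le w_k+C/m$ on $B_j'\cap B_k'$, with $C$ independent of
$m$. Indeed, by H\"ormander's estimate with a cutoff, the kernels at $x$ of $B_j$
and of a smaller ball centered at $x$ are comparable, uniformly in the
plurisubharmonic weight. On the smaller ball $\rho_j-\rho_k$ is the real part of a
holomorphic function, so the two weighted spaces are identified.

Choose smooth functions $\eta_j$ equal to $0$ on $B_j''$ and to $-1$ near
$\partial B_j'$. Since $\chi_{w_j}\ge\omega/((1+\epsilon)\zeta)$, we can fix $\epsilon'>0$ with
$\chi_{w_j+\epsilon'\eta_j}\ge(1-\epsilon)\chi_{w_j}$. For $m>C/\epsilon'$ put
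\[
\tilde w(x)=\max\{w_j(x)+\epsilon'\eta_j(x):x\in B_j'\}.
\]
The $j$-th function can be omitted near $\partial B_j'$. So by Lemma \ref{ops}(i),
$R=\chi_{\tilde w}\in\cP$ is a $\frac{1+\epsilon}{1-\epsilon}\zeta$-subsolution. By Lemma \ref{meas},
$V(R)>0$ and $\mu(R)\le\frac{1+\epsilon}{1-\epsilon}\zeta$.

Locally $\tilde w=\frac1m\log\sum|g_l|^2+O(1)$, where the $g_l$ generate the multiplier
ideal sheaf of $e^{-mw}$ \cite{De}. On a log resolution $\pi$ of this sheaf,
$\pi^*R=[D]+R'$, where $D$ is effective and $R'\ge0$ has bounded potentials. The
class $\pi^*[\chi]-[D]$ is thus nef and big, and the quotient in \eqref{zmin}
equals $\mu(R)$. Letting $\epsilon\to0$ gives $\zeta_{\min}\le\zeta$. \qed

\end{document}
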